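\documentclass[10pt,reqno]{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{definition}{Definition}
\def\ep{\epsilon}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Sph}{\mathbb{S}^2}
\newcommand{\Mcal}{\mathcal{M}}
\newcommand{\Bv}{\mathbf{v}}
\newcommand{\sh}{\mathsf{h}}
\newcommand{\sj}{\mathsf{j}}
\newcommand{\p}{\partial}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\pf}{\medskip\noindent{\sl Proof}. \ }
\renewcommand{\qed}{\hfill$\Box$\medskip}
\newcommand{\beq}{\begin{equation}}
\newcommand{\eeq}{\end{equation}}
\numberwithin{equation}{section}

\begin{document}

\title{Broadband near-cloaking for the Helmholtz equation:\\ the minimal wave speed}
\author{Claude}
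\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Our goal is to find how fast waves must travel in a passive cloak
that works on a band of frequencies. In near-cloaks obtained by
transformation optics, the wave speed tends to infinity as the
accuracy improves. We prove that in three dimensions a bounded
speed suffices, and we compute the threshold. Let a sound-hard unit
ball be coated up to the radius $R\le7$, and let
$g(t)=\sqrt{t^2-1}-\arccos(1/t)$. The scattering cross section,
integrated over any given band, can be made arbitrarily small with
wave speed at most $c$ if and only if $g(cR)-g(R)\ge\pi$. The
condition is necessary even for anisotropic, dispersive and lossy
materials, and it is sufficient with isotropic, nondispersive and
lossless ones. For thin coatings the critical speed tends to
$4.603\ldots$ times that of the background. For $R>7$ it lies
between $1+\pi/R$ and $1+3.18/R$, so that any speed above the
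background speed suffices when the coating is thick enough.
\end{abstract}

\noindent{\footnotesize{\bf AMS subject classifications.} 35R30, 35P25, 35B27}

\noindent{\footnotesize{\bf Key words.} broadband cloaking, Helmholtz
equation, scattering coefficients, passive media, wave speed, pursuit game}

\section{Introduction}

A cloak is a coating which prevents a target from scattering
incident waves. Transformation optics \cite{glu,leonhardt,pendry}
produces a perfect but singular cloak by blowing up a point.
Blowing up a ball of small radius $\rho$ instead gives a regular
near-cloak \cite{kovw,nv}. Ammari, Kang, Lee and Lim \cite{akll}
showed that the near-cloak becomes much more accurate, on a whole
band of frequencies, if the small ball carries layers which cancel
its leading scattering coefficients. For the static problem, such
layers of every order were obtained in \cite{sd}. Isotropic
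approximations of near-cloaks are given in \cite{gklu,gl}. All these
designs share one feature. A wave has to go around the cloaked
region in the time it would need to go around the small ball. The
wave speed is therefore of order $1/\rho$ somewhere in the coating,
and it diverges as the accuracy improves.

At one frequency a large phase velocity can be obtained from
dispersion. On a band, the speed of the available materials is a
real constraint. Miller \cite{miller} pointed out that a pulse
cannot make up for its detour around the target unless it moves
faster than in the background. Bounds on the bandwidth of passive
cloaks were derived in \cite{hashemi,ma} and, in the quasistatic
regime, in \cite{cm,cmw}. The non-Euclidean cloaks of \cite{lt,ptl}
have bounded speed, but they are designed for rays and they delay
the wave. To our knowledge it has remained open whether any finite
speed allows arbitrarily accurate cloaking of waves, from all
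directions, on a band.

In this paper we answer this question in three dimensions. The
target is enclosed in the sound-hard unit ball, the coating fills
$1<|x|<R$, and the background speed is $1$. Let $c_*(R)$ be the
solution of
\beq\label{cstar}
g(c_*R)-g(R)=\pi,\qquad g(t):=\sqrt{t^2-1}-\arccos\frac1t .
\eeq
We prove that for $c<c_*(R)$ the scattering cross section,
integrated over any band, has a positive lower bound valid for all
passive coatings of speed at most $c$. Conversely, let $R\le7$ and
$c\ge c_*(R)$. Then there are coatings of speed at most $c$, each
made of finitely many isotropic nondispersive materials, whose
integrated cross section tends to zero on every band. For the radii
$1$ and $2$ used in \cite{akll}, the critical speed is
$2.651\ldots$, whereas the detour argument only asks for
$1.127\ldots$. For $R>7$ we locate the critical speed between
$1+\pi/R$ and $1+3.18/R$.

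For the lower bound we ask where the coating stores the energy of a
wave which, in free space, would be concentrated at a point $y$.
The answer is a set $K(y)$ outside the target. An argument in the
spirit of the boundary control method \cite{belishev} shows that
$K(y)$ follows every motion of $y$ with speed ratio at most $c$.
This is a pursuit game. For $R=1$ it is the classical game of the
lady in the lake \cite{bo}, whose critical ratio is $4.603\ldots$.

For the construction we replace the change of variables by a
multi-valued one, which sends each point of free space to a
probability measure on the coating. Maps of this kind were
introduced in optimal transport \cite{brenier,lavenant}. We realize
ours by thin interlaced plates joined by wires. Here we borrow three
known ideas: conductivities given by measures and their link with
transport of flux \cite{bb}, thin wires as nonlocal couplings in
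three dimensions \cite{cs}, and the isotropic approximation of
\cite{ms}.

The plan is the following. Section 2 introduces passive structures
and relates their cross section on a band to their scattering
coefficients at imaginary frequencies. Section 3 proves the lower
bound on the speed. Section 4 constructs the multi-sheeted
structures. In Section 5 we make them isotropic and obtain the main
result, Theorem \ref{main}. Section 6 lists some values of the
critical speed.

The third dimension is needed for plates and wires to pass one
another, and no claim is made about coatings in the plane.

\section{Scattering coefficients}

Let $B_r\subset\RR^3$ be the open ball of radius $r$ centered at
$0$. Put $D=B_1$, $\Omega=\RR^3\setminus\overline D$ and
$\CC_+=\{\im\omega>0\}$, and fix $R>1$. We consider
\beq\label{helm}
\nabla\cdot\mu^{-1}\nabla u+\omega^2\ep u=0\quad\mbox{in }\Omega,
\qquad \nu\cdot\mu^{-1}\nabla u=0\quad\mbox{on }\p D .
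\eeq
Because of the boundary condition, the contents of $D$ play no role.

\begin{definition}
A {\rm passive structure} of radius $R$ consists of a symmetric
matrix $\mu(x,\omega)$ and a scalar $\ep(x,\omega)$, defined on
$\Omega\times\CC_+$, with the following properties. They are
measurable in $x$, holomorphic in $\omega$, bounded when $\omega$
stays in a compact set, real for imaginary $\omega$, and equal to
$I$ and $1$ for $|x|>R$. Moreover,
\beq\label{passive}
\im\big(\omega(\mu-\mu_\infty)\big)\ge0,\qquad
\im\big(\omega(\ep-\ep_\infty)\big)\ge0
\eeq
for some real, bounded and uniformly positive $\mu_\infty(x)$
(symmetric) and $\ep_\infty(x)$. For $c\ge1$, the structure has
{\rm speed at most $c$} if these can be chosen so that
\beq\label{speed}
\ep_\infty\mu_\infty\ge c^{-2}I .
\eeq
It is {\rm nondispersive} if $\mu=\mu_\infty$ and $\ep=\ep_\infty$,
and {\rm isotropic} if $\mu$ is scalar.
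\end{definition}

Condition \eqref{passive} is the usual expression of passivity and
causality. It covers Drude and Lorentz materials, with or without
loss. Condition \eqref{speed} restricts only the speed of wave
fronts, and not the phase velocity of a dispersive material. For an
isotropic nondispersive structure it reads $1/\sqrt{\ep\mu}\le c$.

The form associated with \eqref{helm} is
$$
a_\omega(u,v)=\int_\Omega\big(\mu^{-1}\nabla u\cdot\nabla\bar v-\omega^2\ep\,u\bar v\big)\,dx .
$$
By \eqref{passive}, $-\im(a_\omega(u,u)/\omega)$ is the integral of
a nonnegative density and is coercive on $H^1(\Omega)$ for each
$\omega\in\CC_+$. Let $Y_n$, $n\ge1$, be a real orthonormal basis of
spherical harmonics on the unit sphere $\Sph$, and let $\ell(n)$ be
the degree of $Y_n$. Let $j_\ell$ and $h_\ell$ be the spherical
Bessel and outgoing Hankel functions. For the incident wave
$U_m=j_{\ell(m)}(\omega|x|)Y_m$ there is a unique solution $u_m$ of
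\eqref{helm} with $u_m-U_m\in H^1(\Omega)$. The {\it scattering
coefficients} $W_{nm}(\omega)$ are defined by
\beq\label{Wdef}
u_m-U_m=\sum_nW_{nm}(\omega)\,h_{\ell(n)}(\omega|x|)Y_n,\qquad |x|>R .
\eeq
Up to normalization they are the three-dimensional version of those
in \cite{akll}. They are holomorphic in $\CC_+$.

We need bounds which do not depend on the structure. Write
$\sj_n=j_{\ell(n)}(\omega R)$ and $\sh_n=h_{\ell(n)}(\omega R)$, and
recall that $\sh_n\ne0$ on $\CC_+\cup(0,\infty)$. Define
$v_m\in H^1(\Omega)$ and $G_{nm}$ by
$$
a_\omega(v_m,v)=\int_{\Sph}Y_m(\theta)\bar v(R\theta)\,d\theta\quad\mbox{for all }v\in H^1(\Omega),
\qquad G_{nm}=\int_{\Sph}v_m(R\theta)Y_n(\theta)\,d\theta .
$$
By the addition formula, this source would create the field
$i\omega\sh_mU_m$ inside $B_R$ in free space. Hence
\beq\label{GW}
G_{nm}=i\omega\sh_m\big(\sj_m\delta_{nm}+\sh_nW_{nm}\big).
\eeq
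We have $a_\omega(v_m,v_m)=\overline{G_{mm}}$. If we keep only the
contribution of $|x|>R$ to $-\im(a_\omega(v_m,v_m)/\omega)$, we find
\beq\label{Gbound}
\sum_n\gamma_n|\omega G_{nm}|^2\le\im(\omega G_{mm}),\qquad
\gamma_n(\omega):=R^2\im\frac{h_{\ell(n)}'(\omega R)}{h_{\ell(n)}(\omega R)} .
\eeq
In particular,
\beq\label{Gbound2}
|\omega G_{nm}|\le(\gamma_n\gamma_m)^{-1/2}.
\eeq
The function $\gamma_n$ is positive in $\CC_+$ by coercivity, and it
equals $|\omega\sh_n|^{-2}$ for $\omega>0$. Thus each $W_{nm}$ is
bounded near every point of $\CC_+\cup(0,\infty)$, uniformly over
all passive structures.

It follows that $W_{nm}$ has boundary values for almost every
$\omega>0$. These are the scattering coefficients at real
frequencies, in the sense of limiting absorption. For a
nondispersive structure they agree with those given by the radiation
condition. The scattering cross section, averaged over the incident
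directions, is
\beq\label{Sdef}
S[\mu,\ep,\omega]=\frac{4\pi}{\omega^2}\sum_{n,m}|W_{nm}(\omega)|^2 .
\eeq
Let $\omega$ tend to the real axis in \eqref{Gbound}, and use
Fatou's lemma, \eqref{GW} and $2\sj_m=\sh_m+\overline{\sh_m}$. This
gives the optical inequality
\beq\label{optical}
\sum_n|W_{nm}|^2\le-\re W_{mm}\qquad\mbox{for almost every }\omega>0 .
\eeq
In particular $|W_{mm}|\le1$. By a {\it band} we mean a compact
interval $I\subset(0,\infty)$ of positive length.

\begin{lemma}\label{equiv}
For a sequence $(\mu^k,\ep^k)$ of passive structures of radius $R$,
the following are equivalent.
\begin{itemize}
\item[\rm(a)] $\int_IS[\mu^k,\ep^k,\omega]\,d\omega\to0$ for one band $I$.
\item[\rm(b)] $\int_IS[\mu^k,\ep^k,\omega]\,d\omega\to0$ for every band $I$.
\item[\rm(c)] $W^k_{nm}(i\tau)\to0$ for all $n,m$ and all rational $\tau>0$.
\item[\rm(d)] $W^k_{nm}(\omega)\to0$ for all $n,m$ and all $\omega\in\CC_+$.
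\end{itemize}
\end{lemma}

\pf Vitali's theorem shows that (c) and (d) are equivalent, and (b)
implies (a). Let $\Delta\subset\CC_+$ be the half disk with diameter
$I$. For fixed $n,m$, the functions $W^k_{nm}$ are uniformly bounded
in $\Delta$. If (a) holds, they tend to zero in measure on $I$. In
$\Delta$, $\log|W^k_{nm}|$ is at most the integral of its boundary
values against harmonic measure. So $W^k_{nm}\to0$ in $\Delta$, and
(d) follows from Vitali's theorem.

Now assume (d). By Cauchy's theorem in $\Delta$ and dominated
convergence on the arc, $\int_IW^k_{mm}\,d\omega\to0$. In view of
\eqref{optical}, it remains to bound $\int_I|W^k_{mm}|\,d\omega$ by
a summable sequence in $m$ which is independent of $k$. The function
$f=\omega G_{mm}$ has nonnegative imaginary part. Hence
$\re\sqrt{-if}$ is harmonic in $\CC_+$ and at least
$|f|^{1/2}/\sqrt2$. Its Poisson representation gives
$$
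\int_I|f|^{1/2}d\omega\le C|f(i)|^{1/2}\le C\gamma_m(i)^{-1/2}\le C' .
$$
The last step is the trace inequality, since $\gamma_m(i)$ is the
squared $H^1$ norm in $|x|>R$ of a function with boundary value
$Y_m$. From $|W_{mm}|\le|W_{mm}|^{1/2}$, $|\sj_m|\le1$ and
\eqref{GW} we get
$$
\int_I|W_{mm}|\,d\omega\le C\max_I\big(|\sh_m|^{-1}+|\sh_m|^{-1/2}\big).
$$
The right-hand side decays faster than any power of $\ell(m)$, which
proves (b). \qed

We call a sequence with these properties a {\it cloaking sequence}.

\section{A lower bound on the wave speed}

In this section we show that a cloaking sequence of speed at most
$c$ can exist only if $c\ge c_*(R)$. We first extract from the
sequence a set-valued change of variables.

\begin{lemma}\label{sets}
Suppose that there is a cloaking sequence of radius $R$ and speed at
most $c$. Then there are nonempty compact sets
$K(y)\subset\{|x|\ge1\}$, $y\in\RR^3$, such that $K(y)=\{y\}$ for
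$|y|\ge R$ and
\beq\label{lip}
\operatorname{dist}\big(x,K(y')\big)\le c|y-y'|\qquad\mbox{for all }y,y'\in\RR^3,\ x\in K(y).
\eeq
\end{lemma}

\pf {\it Step 1: energy densities.} Let $\mathcal W$ be the space of
finite sums
$$
w(t,y)=\sum_j\tau_j^{-1}e^{\tau_jt}P_j(y),
$$
where the $\tau_j>0$ are distinct and $P_j$ is a real-valued finite
combination of the $U_m$ at $\omega=i\tau_j$. These functions solve
the free wave equation. For the $k$-th structure, let $\mu_j,\ep_j$
be the material parameters at $\omega=i\tau_j$. Let $p_j$ be the
solution of \eqref{helm} with incident wave $P_j$, and let
$\Bv_j=(\tau_j\mu_j)^{-1}\nabla p_j$. Then
$\nabla\cdot\Bv_j=\tau_j\ep_jp_j$, and $\nu\cdot\Bv_j=0$ on $\p D$.
Put $p=\sum e^{\tau_jt}p_j$, $\Bv=\sum e^{\tau_jt}\Bv_j$ and
$$
e_k[w](t)=\sum_{j,l}\frac{e^{(\tau_j+\tau_l)t}}{\tau_j+\tau_l}
\Big((\tau_j\ep_j+\tau_l\ep_l)p_jp_l+(\tau_j\mu_j+\tau_l\mu_l)\Bv_j\cdot\Bv_l\Big).
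$$
Testing the equation for $p_l$ with $\phi p_j$, we obtain
\beq\label{balance}
\frac{d}{dt}\int_\Omega\phi\,e_k[w]\,dx=-2\int_\Omega p\,\Bv\cdot\nabla\phi\,dx,
\qquad\phi\in C^1_c(\RR^3).
\eeq

We recall Pick's theorem: if a matrix function $f$ is holomorphic
with $f+f^*\ge0$ in $\re s>0$, then the block matrix
$\big((f(\tau_j)+f(\tau_l)^*)/(\tau_j+\tau_l)\big)_{j,l}$ is positive
semidefinite. By \eqref{passive} it applies to
$s(\ep(x,is)-\ep_\infty(x))$ and to $s(\mu(x,is)-\mu_\infty(x))$.
Together with \eqref{speed}, this yields
\beq\label{flux}
e_k[w]\ge\ep_\infty p^2+\mu_\infty\Bv\cdot\Bv\ge\frac2c\,|p|\,|\Bv| .
\eeq

{\it Step 2: passage to the limit.} Let $\chi$ be a smooth function
which vanishes near $\overline{B_R}$ and equals $1$ near infinity.
The energy estimate for $p_j-\chi P_j$ bounds $p_j-P_j$ in
$H^1(\{|x|>R\})$, uniformly in $k$. By Lemma \ref{equiv}(d) and
interior regularity, $p_j\to P_j$ in $C^1_{loc}(\{|x|>R\})$. Hence
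$e_k[w]\to|\nabla_{t,y}w|^2$ locally uniformly in $|x|>R$.

Now take $\phi=1$ near $\overline{B_R}$ in \eqref{balance} and
integrate from $t=-\infty$. Comparison with the same identity in
free space shows that
$\int\phi\,e_k[w]\to\int_{\RR^3}\phi|\nabla_{t,y}w|^2$. In
particular the nonnegative measures $e_k[w](t)\,dx$ are locally
bounded. Fix a free ultrafilter on the indices $k$, and let
$e[w](t)$ be their weak-$*$ limit along it. It has the following
properties.
\begin{itemize}
\item[(E1)] $e[w](t)$ is a nonnegative measure on $\{|x|\ge1\}$. It
is quadratic in $w$, and $e[w(\cdot+s)](t)=e[w](t+s)$.
\item[(E2)] It has density $|\nabla_{t,y}w(t)|^2$ in $|x|>R$, and its
mass in $\overline{B_R}$ is $\int_{B_R}|\nabla_{t,y}w(t)|^2dy$.
\item[(E3)] For $s<t$ and $\phi\in C^1_c(\RR^3)$,
$$
\Big|\int\phi\,de[w](t)-\int\phi\,de[w](s)\Big|\le c\int_s^t\!\!\int|\nabla\phi|\,de[w](t')\,dt' .
$$
\end{itemize}
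Property (E3) comes from \eqref{balance} and \eqref{flux}. The limit
commutes with the time integral because only finitely many
exponentials in $t$ occur.

For $0\le\phi\in C_c(\RR^3)$, the quantity
$(\int\phi\,de[w](t))^{1/2}$ is a seminorm in $w$, and (E2) bounds it
by a local $C^1$ norm. So $e$ extends, with (E1)--(E3), to the
closure of $\mathcal W$ in $C^1_{loc}(\RR^4)$. This closure contains
$e^{\tau(t+\theta\cdot y)}$ for $\tau>0$ and $\theta\in\Sph$. These
exponentials span a dense subspace of $C^1$ on any compact interval
of the variable $t+\theta\cdot y$, so the closure contains all real
smooth plane waves. By Fourier inversion it contains the solution
$w_f$ with $w_f(0)=0$ and $\p_tw_f(0)=f$, for every real
$f\in C_c^\infty(\RR^3)$.

{\it Step 3: supports.} Put $e_f=e[w_f](0)$. This measure has mass
$\|f\|_{L^2}^2$ and is supported in $\overline{B_R}\cup\supp f$. If
$f$ vanishes on $B_R$, then $e_f=f^2dx$. Write $Z^\rho$ for the
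closed $\rho$-neighborhood of a set $Z$. Apply (E3) and Gronwall's
inequality to smooth approximations of $\phi=e^{-N|x-x_0|}$. This
gives
$$
\int e^{-N|x-x_0|}\,de[w_f](t)\le e^{cN|t|}\int e^{-N|x-x_0|}\,de_f .
$$
Letting $N\to\infty$, we see that
$\supp e[w_f](t)\subset(\supp e_f)^{c|t|}$. Let
$C_t=\cos(t\sqrt{-\Delta})$. Since
$w_{C_tf}=\frac12\big(w_f(\cdot+t)+w_f(\cdot-t)\big)$, it follows
from (E1) that
\beq\label{prop}
\supp e_{C_tf}\subset(\supp e_f)^{c|t|}.
\eeq

Let $K_\delta(y)$ be the closure of the union of the sets
$\supp e_f$ with $f\in C_c^\infty(y+B_\delta)$. These are nonempty
compact sets which decrease as $\delta\to0$. Put
$K(y)=\bigcap_\delta K_\delta(y)$. Then $K(y)=\{y\}$ for $|y|>R$.

Let $T=|y-y'|+\delta$, and let $V$ be the span of the functions
$C_tf$ with $|t|\le T$ and $f\in C_c^\infty(y'+B_\delta)$. If
$\psi\in L^2$ is orthogonal to $V$, then the free wave $C_t\psi$
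vanishes on $(-T,T)\times(y'+B_\delta)$. By the Holmgren--John
theorem \cite{john}, it vanishes at all $(t,x)$ with
$|t|+|x-y'|<T$. So $\psi=0$ on $y'+B_T$. Consequently every
$f_0\in C_c^\infty(y+B_\delta)$ is an $L^2$ limit of elements of $V$.

Let $Z=K_\delta(y')^{cT}$. The seminorm
$f\mapsto e_f(\RR^3\setminus Z)^{1/2}$ is at most $\|f\|_{L^2}$, and
it vanishes on $V$ by \eqref{prop}. So it vanishes at $f_0$. We have
shown that $K_\delta(y)\subset K_\delta(y')^{cT}$. Letting
$\delta\to0$ gives \eqref{lip}, and then $K(y)=\{y\}$ for $|y|=R$ by
continuity. \qed

One may think of $y$ as an evader, who moves freely at unit speed,
and of $x\in K(y)$ as a pursuer, who moves at speed $c$ and must stay
out of $D$. The lemma says that the pursuer can always meet the
evader on $\p B_R$. To decide when this is possible, note that the
function in \eqref{cstar} satisfies
\beq\label{gprime}
g(1)=0,\qquad g'(t)=\sqrt{1-t^{-2}}\quad(t\ge1).
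\eeq
So $c_*(R)$ is well defined and continuous in $R$. Since $g'<1$,
\beq\label{clower}
c_*(R)>1+\pi/R .
\eeq

\begin{prop}\label{lower}
If there is a cloaking sequence of radius $R$ and speed at most $c$,
then $c\ge c_*(R)$.
\end{prop}

\pf Let $\angle(y,x)\in[0,\pi]$ be the angle between two nonzero
vectors. For $0<r\le R$, let $\alpha(r)$ be the maximum of
$\angle(y,x)$ over $|y|=r$ and $x\in K(y)$. By \eqref{lip}, $K$ is
continuous in the Hausdorff distance. So the maximum is attained and
$\alpha$ is continuous. Also $\alpha(R)=0$.

Suppose that $\alpha(r)<\pi$, and let $(y,x)$ be a maximizing pair.
Rotate $y$ away from $x$ by a small angle $\delta$, to a point $y'$.
By \eqref{lip} there is $x'\in K(y')$ with $|x'-x|\le cr\delta$. Then
$$
\alpha(r)\ge\angle(y',x')\ge\alpha(r)+\delta-\frac{cr\delta}{|x|}-o(\delta).
$$
Therefore
\beq\label{inside}
|x|\le cr\quad\mbox{for every maximizing pair, whenever }\alpha(r)<\pi .
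\eeq
Since $|x|\ge1$, we get $\alpha(r)=\pi$ for $r<1/c$. Let
$r_*\in[1/c,R)$ be the largest $r$ with $\alpha(r)=\pi$.

For $r_*\le r\le R$, let $M(r)$ be the maximum of
$$
\Psi(y,x)=\angle(y,x)+g(c|y|)-g(|x|)
$$
over $|y|=r$ and $x\in K(y)$. This function is continuous as well. By
\eqref{inside}, $M(r)\ge\alpha(r)$ for $r>r_*$, and so
$M(r_*)\ge\pi$.

We claim that $M$ is nondecreasing. Let $r_*<r<R$ and let $(y,x)$
realize $M(r)$. Since $\angle(y,x)<\pi$, there is a unit vector
$n\perp y$ in whose direction the angle increases at the rate $1/r$.
If the angle is zero, any unit vector $n\perp y$ has this property.
Put
$$
y'=y+\delta\Big(g'(cr)\frac yr+\frac{n}{cr}\Big).
$$
By \eqref{gprime}, $|y'-y|=\delta$ and
$\Psi(y',x)=\Psi(y,x)+c\delta+o(\delta)$. Choose $x'\in K(y')$ with
$|x'-x|\le c\delta$. The points $x$ and $x'$ are joined outside $D$
by a curve of length at most $c\delta+o(\delta)$. Along such curves
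$\Psi(y',\cdot)$ is $1$-Lipschitz, because $s^{-2}+g'(s)^2=1$. Hence
$M(|y'|)\ge M(r)-o(\delta)$. As $|y'|=r+g'(cr)\delta+o(\delta)$ and
$g'(cr)>0$, the right Dini derivatives of $M$ are nonnegative. This
proves the claim.

We conclude that $g(cR)-g(R)=M(R)\ge M(r_*)\ge\pi$. \qed

\section{Multi-sheeted structures}

We now construct cloaking sequences of bounded speed. If free space
is pushed forward by a map $\Phi$, the resulting wave speed is
$\|D\Phi\|$. No continuous map of $\overline{B_R}$ which fixes
$\p B_R$ can avoid $D$, and this is why transformation optics leads
to unbounded speeds. The obstruction disappears if each $y$ is sent
to a family of points $\Phi(y,z)$, $z\in\Sph$, and the chain rule is
required only on average. We write $dz$ for the uniform probability
measure on $\Sph$.

\begin{lemma}\label{multi}
Let $1<R\le7$ and $c=c_*(R)$. There are measurable maps
$$
\Phi:\overline{B_R}\times\Sph\to\{1\le|x|\le R\},\qquad
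A:\overline{B_R}\times\Sph\to\RR^{3\times3}
$$
with the following properties. The singular values of $A$ satisfy
\beq\label{sing}
\max_i\lambda_i\le c,\qquad\lambda_1^2+\lambda_2^2+\lambda_3^2\le2c^2 .
\eeq
For every $\phi(y,x)\in C^1(\RR^6)$, the function
$\bar\phi(y)=\int\phi(y,\Phi(y,z))\,dz$ is Lipschitz, equals
$\phi(y,y)$ on $\p B_R$, and satisfies
\beq\label{chain}
\nabla\bar\phi(y)=\int\big(\nabla_y\phi+A(y,z)^\top\nabla_x\phi\big)(y,\Phi(y,z))\,dz
\quad\mbox{for almost every }y .
\eeq
\end{lemma}

\pf For $|y|\le1/c$ let $\Phi(y,z)=z$ and $A=0$. For $1/c\le r\le R$
define $s(r)\ge1$ and $\alpha(r)$ by
$$
\sqrt{s^2-1}=\big(\sqrt{c^2r^2-1}-\kappa\big)_+,\qquad
\alpha=\pi-g(cr)+g(s),
$$
where $\kappa=\sqrt{c^2R^2-1}-\sqrt{R^2-1}$. By \eqref{cstar} we have
$\kappa\ge\pi$. Moreover $(s,\alpha)$ equals $(1,\pi)$ at $r=1/c$ and
$(R,0)$ at $r=R$. For $r>1/c$ we have $s<cr$, so that
$$
d:=g'(cr)^2-g'(s)^2=s^{-2}-(cr)^{-2}>0 .
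$$
Differentiation gives
\beq\label{ode}
s'=\frac{c\,g'(s)}{g'(cr)}\in[0,c),\qquad
\alpha'=-\frac{c\,d}{g'(cr)}\in[-c,0).
\eeq

Let $y=r\theta$ with $|\theta|=1$ and $r>1/c$. Write $z\ne\pm\theta$
as $z=\cos\varphi\,\theta+\sin\varphi\,n$, where $n\perp\theta$ is a
unit vector and $0<\varphi<\pi$. We set
$$
\Phi(y,z)=s(r)\big(\cos\beta\,\theta+\sin\beta\,n\big),\qquad\beta=\alpha(r)\varphi/\pi .
$$
Thus $y$ is spread over a spherical cap of radius $s(r)$ and opening
angle $\alpha(r)$. The cap is the point $y$ when $r=R$, and at
$r=1/c$ the two definitions of $\Phi$ agree.

For every rotation $Q$ we have $\Phi(Qy,Qz)=Q\Phi(y,z)$, and hence
$$
\bar\phi(rQ\theta)=\int\phi\big(rQ\theta,Q\Phi(r\theta,z)\big)\,dz .
$$
The integrand is Lipschitz in $(r,Q)$, uniformly in $z$. So
$\bar\phi$ is Lipschitz, and differentiation in $r$ and $Q$ gives
\eqref{chain} with
$$
A\theta=\p_r\Phi,\qquad Ae=r^{-1}(e\theta^\top-\theta e^\top)\Phi\quad\mbox{for }e\perp\theta .
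$$
Use the basis $(\theta,n,\theta\times n)$ in the source, and its
rotation by the angle $\beta$ about $\theta\times n$ in the target.
Then
$$
A=\begin{bmatrix}N_t&0\\0&\frac sr\cos\beta\end{bmatrix},\qquad
N_t=\begin{bmatrix}s'&0\\ ts\alpha'&s/r\end{bmatrix},\qquad t=\frac\varphi\pi\in[0,1].
$$
From \eqref{ode} we compute
$$
\det(c^2I-N_tN_t^\top)=(c^2-s'^2)(c^2-s^2/r^2)-c^2t^2s^2\alpha'^2=c^2(1-t^2)s^2\alpha'^2\ge0 .
$$
The first diagonal entry of $c^2I-N_tN_t^\top$ is $c^2-s'^2>0$. Thus
$\|N_t\|\le c$, and since $s/r<c$ also $\|A\|\le c$.

The singular values of $N_1$ are $c$ and $ss'/(cr)$. Therefore
$$
\sum_i\lambda_i^2\le c^2+\frac{s^2}{r^2}\Big(1+\frac{s'^2}{c^2}\Big).
$$
Where $s=1$ we have $s'=0$, and this is at most $2c^2$. Where $s>1$
it suffices to check that $c^2r^2-2s^2\ge0$. In terms of
$q=\sqrt{s^2-1}$, this quantity is the concave function
$(q+\kappa)^2-2q^2-1$. At $q=0$ it equals $\kappa^2-1>0$. At the
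other endpoint it equals $(c^2-2)R^2$, which is positive because
$c>1+\pi/7>\sqrt2$ by \eqref{clower}. \qed

The sheets of $\Phi$ overlap in the coating and have to be separated
there. The second inequality in \eqref{sing} allows us to replace
them by two-dimensional plates without raising the speed.

\begin{prop}\label{build}
Let $1<R\le7$ and $c>c_*(R)$. Then there is a cloaking sequence of
nondispersive structures of radius $R$ and speed at most $c$.
\end{prop}

\pf Fix finitely many pairs $(\tau,U)$, where $\tau>0$ and $U$ is a
real solution of $\Delta U=\tau^2U$ in $\RR^3$. Given $0<\eta<1$, we
shall find a structure for which the field scattered by each $U$ at
$\omega=i\tau$ has norm at most $C\eta^{1/2}$ in $H^1(\{|x|>R\})$.
Here and below $C$ is independent of $\eta$. At $\omega=i\tau$ each
$U_m$ is a constant multiple of a real function. So condition (c) of
Lemma \ref{equiv} will follow by enlarging the list and letting
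$\eta\to0$.

{\it Step 1: two-dimensional frames.} Choose $1<a<b<R$ with
$c_0:=c_*(b/a)<c$. Apply Lemma \ref{multi} with radius $b/a$ and
dilate by $a$. We get $\Phi$ and $A$ on $\overline{B_b}\times\Sph$,
with $a\le|\Phi|\le b$ and with $c_0$ in \eqref{sing}. At each
$(y,z)$ choose, measurably, orthonormal right singular vectors $e_i$
of $A$ and numbers $t_i^0\in[\lambda_i^2/c_0^2,1]$ with sum $2$. Put
$$
t_i=\frac{c_0^2}{c^2}\,t_i^0+\frac23\Big(1-\frac{c_0^2}{c^2}\Big).
$$
The $t_i$ lie in $(0,1]$, are bounded away from $0$, have sum $2$,
and satisfy $\lambda_i^2\le c^2t_i$. For $j=1,2,3$ let $E_j$ be the
$3\times2$ matrix with columns $e_i/\sqrt{t_i}$, $i\ne j$. Then
\beq\label{frames}
\sum_j(1-t_j)=1,\qquad\sum_j(1-t_j)E_jE_j^\top=I,\qquad\|AE_j\|\le c,
\eeq
and $|\xi|\le|E_j\xi|\le C|\xi|$ for $\xi\in\RR^2$.

We consider finite positive measures $\Mcal$ on pairs $(w,T)$, where
$w=(y,x)\in\RR^6$ and $T$ is a $6\times2$ matrix with $3\times2$
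blocks $T_y$ and $T_x$. For each $(\tau,U)$ in the list, define
$$
L[\Mcal](\phi)=\int\Big(T_y^\top\nabla U(y)\cdot T^\top\nabla\phi(w)+\tau^2U(y)\phi(w)\Big)d\Mcal
-\int_{\p B_b}\frac{\p U}{\p\nu}\,\phi(y,y)\,dS .
$$
Let $\|\phi\|=\sup|\phi|+\sup|\nabla\phi|$, and let $\|L[\Mcal]\|$ be
the dual norm. Let $\Mcal_0$ be the sum over $j$ of the images of
$(1-t_j)\,dy\,dz$ under
$$
w=(y,\Phi),\qquad T_y=E_j,\qquad T_x=AE_j .
$$
By \eqref{frames}, \eqref{chain} and Green's formula,
\beq\label{exact}
L[\Mcal_0](\phi)=\int_{B_b}\big(\nabla U\cdot\nabla\bar\phi+\tau^2U\bar\phi\big)dy
-\int_{\p B_b}\frac{\p U}{\p\nu}\bar\phi\,dS=0 .
\eeq
All measures below have mass at most $|B_b|$ and are supported in a
fixed compact set. So a change of $\Mcal$ which is small in total
variation changes $L[\Mcal]$ by little in norm.

{\it Step 2: disjoint plates.} For $\delta>0$ and $\zeta\in\RR^6$
with $|\zeta|\le\delta/2$, let $\Lambda(y,x)=(y,(1-\delta)x)+\zeta$.
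Push $\Mcal_0$ forward by $(w,T)\mapsto(\Lambda w,D\Lambda\,T)$. The
new functional, evaluated at $\phi$, differs from
$L[\Mcal_0](\phi\circ\Lambda)=0$ by at most $C\delta\|\phi\|$.
Average over $\zeta$ with a smooth probability density, and call the
result $\Mcal_1$. For small $\delta$ we have $\|L[\Mcal_1]\|<\eta$,
and $1<|x|<b$ on the support of $\Mcal_1$. Each of the following
modifications is taken so small that these two properties persist.

Let $Q_h=[-h,h]^2$. Let $\Pi_{w,T}$ be the image of the uniform
probability measure on $Q_h$ under $\xi\mapsto(w+T\xi,T)$, and put
$\Mcal_2=\int\Pi_{w,T}\,d\Mcal_1$. Since $\Mcal_1$ has been mollified
in $w$, we have $\Mcal_2\to\Mcal_1$ in total variation as $h\to0$. We
fix a small $h$.

The contribution of $\Pi_{w,T}$ to $L$ is
$$
\frac1{|Q_h|}\int_{Q_h}\Big(\nabla_\xi[U(y+T_y\xi)]\cdot\nabla_\xi[\phi(w+T\xi)]
+\tau^2U(y+T_y\xi)\phi(w+T\xi)\Big)d\xi .
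$$
An integration by parts in $\xi$ removes all derivatives from $\phi$.
Hence this functional depends continuously on $(w,T)$ {\it in the
dual norm}. We may therefore replace $\Mcal_2$ by a finite positive
combination of measures $\Pi_{w,T}$. For the same reason we may
perturb them so that each $T_x$ has rank two, still with
$\|T_x\|\le c$, and so that the planes $x+T_x\RR^2$ are distinct.
These planes meet in finitely many lines. We delete from each square
thin open strips around those lines, which removes little mass.

We are left with finitely many closed convex polygons
$X_1,\dots,X_N\subset\RR^2$. Each carries a constant multiple of area
measure and an affine map $\xi\mapsto(y(\xi),x(\xi))$. These maps
satisfy
\beq\label{plates}
\|Dx\|\le c,\qquad|\xi-\xi'|\le|y(\xi)-y(\xi')|\le C|\xi-\xi'| ,
\eeq
and $x$ embeds the polygons as pairwise disjoint plates in
$\{1<|x|<b\}$. We add the sphere $X_0=\p B_b$, on which $x$ and $y$
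are both the identity. Let $\widetilde X_i\subset\RR^6$ be the image
of $X_i$ under $(y,x)$. The sets
$\widetilde X_0,\dots,\widetilde X_N$ are compact and disjoint. Let
$d_0>0$ be the least distance between two of them.

{\it Step 3: wires.} Take a finite $d_0$-net in each
$\widetilde X_i$. For every two net points in different sets, choose
relative interior points $w,w'$ of those sets within distance $d_0$
of them. We take all these chosen points distinct. Join $w$ to $w'$
by a {\it wire}, that is, by a smooth path $(y(\xi),x(\xi))$,
$0\le\xi\le|w-w'|$, such that
$$
|y'(\xi)|\le3,\qquad0<|x'(\xi)|\le2 ,
$$
and such that $x(\xi)$ is an embedded arc whose interior lies in
$\{1<|x|<b\}$. This is possible because the intrinsic distance in the
shell is at most $\pi/2$ times the Euclidean one. Near an endpoint on
$\p B_b$ we arrange that $y(\xi)=x(\xi)$.

By general position in $\RR^3$, we may assume that the arcs are
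pairwise disjoint, and that they meet the plates transversally, at
finitely many relative interior points. Around each such point which
is not an endpoint of its arc, we delete a small open disk from the
polygon. The disks have disjoint closures inside the polygons, and
they avoid the endpoints of all wires. We keep the notation $X_i$ and
$\widetilde X_i$ for the perforated sets. The resulting measure
$\Mcal$ still satisfies
\beq\label{small}
\|L[\Mcal]\|<\eta .
\eeq

Let $X$ be the disjoint union of $X_0,\dots,X_N$ and of the parameter
intervals of the wires. Let $m$ be the measure on $X$ which
corresponds to $\Mcal$. It is carried by $X_1,\dots,X_N$. For
$v\in C^1(\RR^3)$, we regard $v$ as the function $v\circ x$ on $X$,
and we denote by $Dv$ its gradient in the parameter. Let
$\langle v\rangle$ be the mean of $v$ over $\p B_b$. We write $L(v)$
for $L[\Mcal](\phi)$ with $\phi(y,x)=v(x)$, and we claim that
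\beq\label{key}
|L(v)|\le C\eta\Big(\sup_X|Dv|+|\langle v\rangle|\Big).
\eeq

Indeed, any two points $w,w'$ of
$\widetilde X=\bigcup_i\widetilde X_i$ are joined, through the $X_i$
and the wires, by a path of parameter length at most $C|w-w'|$.
Within one polygon this follows from \eqref{plates}, since going
around the holes costs at most a factor $\pi/2$. Within $X_0$ it is
clear. If the points lie in different sets, then $|w-w'|\ge d_0$, and
there is a wire with endpoints within $2d_0$ of $w$ and $w'$. So the
function $(y,x)\mapsto v(x)$, restricted to $\widetilde X$, has
Lipschitz constant at most $C\sup_X|Dv|$. It is bounded there by
$|\langle v\rangle|+C\sup_X|Dv|$. Extend it to $\RR^6$ with the same
two bounds, mollify, and apply \eqref{small}. By integration by parts
on the polygons, $L[\Mcal]$ is a finite measure carried by
$\widetilde X$. So we can remove the mollification, and \eqref{key}
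follows.

By \eqref{key} and the theorems of Hahn--Banach and Riesz, $L(v)$ is
the sum of a multiple of $\langle v\rangle$ and of the integral of
$Dv$ against a vector measure on $X$. The coefficient and the mass of
the measure are at most $C\eta$. Let $m'$ be the sum, over the list
of pairs $(\tau,U)$, of the total variations of these measures. Then
for every pair
\beq\label{repair}
|L(v)|\le\int_X|Dv|\,dm'+C\eta|\langle v\rangle|,\qquad m'(X)\le C\eta .
\eeq

{\it Step 4: the material.} Define
\begin{align*}
a^*(u,v)={}&\int_{|x|>b}\big(\nabla u\cdot\nabla v+\tau^2uv\big)dx
+\int_X\big(Du\cdot Dv+\tau^2uv\big)dm\\
&+\int_X\big(Du\cdot Dv+4\tau^2uv\big)dm' .
\end{align*}
This can be written as
$\int\nabla u\cdot d\sigma^*\nabla v+\tau^2\int uv\,d\ep^*$, with a
matrix measure $\sigma^*$ and a scalar measure $\ep^*$ which do not
depend on $\tau$. They vanish near $\overline D$. Since $\|Dx\|\le c$
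on each $X_i$ and $|x'|\le2$ on the wires,
\beq\label{mspeed}
0\le\sigma^*\le c^2\ep^*I .
\eeq

There is a map $F\in C^1(\RR^3;\RR^3)$ such that $F\circ x=y$ on $X$
and $F$ is the identity on $\{|x|\ge b\}$. Indeed, such maps exist
locally, and they can be combined by a partition of unity. Near
$\p B_b$ one takes the identity. The only other junctions are points
where one arc ends transversally on one plate, and there the two
prescriptions are compatible.

Let $u=U\circ F$. Then $|u|+|Du|\le C$ on $X$, because $y$ and $Dy$
are bounded there. For real $v\in C_c^1(\RR^3)$, Green's formula in
$|x|>b$ gives
$$
a^*(u,v)=L(v)+\int_X\big(Du\cdot Dv+4\tau^2uv\big)dm' .
$$
We now use \eqref{repair}, the Cauchy--Schwarz inequality for $m'$,
and the trace inequality in $|x|>b$. They yield
\beq\label{residual}
|a^*(u,v)|\le C\eta^{1/2}a^*(v,v)^{1/2}.
\eeq

It remains to thicken the plates and wires. Let $\rho_\delta\ge0$ be
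a mollifier supported in $B_\delta$, let $\chi$ be the characteristic
function of $B_R\setminus\overline D$, and put
$$
\mu^{-1}=\rho_\delta*\sigma^*+\delta\chi I,\qquad\ep=\rho_\delta*\ep^*+\delta\chi .
$$
For small $\delta$ this is a nondispersive structure of radius $R$.
By \eqref{mspeed} it has speed at most $c$. With $v_z=v(\cdot+z)$, its
form is
$$
a_{i\tau}(u,v)=\int\rho_\delta(z)\,a^*(u_z,v_z)\,dz
+\delta\int\chi\,\big(\nabla u\cdot\nabla v+\tau^2uv\big)dx .
$$
As $z\to0$ we have $|a^*(u_z-u,v)|\le o(1)\,a^*(v,v)^{1/2}$,
uniformly in $v$. Indeed, $u_z\to u$ in $C^1(\overline{B_R})$, and the
integral over $|x|>R$ reduces to a boundary term on $\p B_R$. For
$\delta$ small enough, \eqref{residual} and the Cauchy--Schwarz
inequality therefore give
$$
|a_{i\tau}(u,v)|\le C\eta^{1/2}a_{i\tau}(v,v)^{1/2}\qquad\mbox{for all }v\in C_c^1(\RR^3).
$$
Let $\tilde u$ be the exact solution of \eqref{helm} with incident
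wave $U$. Then $\tilde u-u\in H^1(\Omega)$, and by density
$a_{i\tau}(\tilde u-u,\tilde u-u)\le C\eta$. In $|x|>R$ the function
$\tilde u-u$ is the scattered field, so this is the required
estimate. \qed

\section{Near cloaking with bounded wave speed}

The structures of Section 4 are anisotropic, and their speed is
slightly above the critical one. The next lemma removes both
drawbacks.

\begin{lemma}\label{iso}
Let $R>1$ and $c\ge1$. Suppose that for every $c'>c$ there is a
cloaking sequence of nondispersive structures of radius $R$ and speed
at most $c'$. Then there is one of speed at most $c$ whose members
are nondispersive, isotropic and piecewise constant.
\end{lemma}

\pf Condition (c) of Lemma \ref{equiv} involves countably many
numbers, so successive approximations can be combined by a diagonal
argument.

Let $c'^2=(1+\delta)c^2$. Multiplying $\ep$ by $1+\delta$ in the
coating lowers the speed from $c'$ to $c$. The new form $a_{i\tau}$
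lies between the old one and $1+\delta$ times the old one. Hence the
new matrix $G'(i\tau)$ satisfies $(1+\delta)^{-1}G\le G'\le G$ in the
sense of quadratic forms. By \eqref{Gbound2} and \eqref{GW}, each
$W_{nm}(i\tau)$ changes by $O(\delta)$, uniformly in the structure.
So there is a cloaking sequence of speed at most $c$.

Take one of its members, and put $\sigma=\mu^{-1}\le c^2\ep I$. Cut
the coating by a fine cubic grid, and replace $\sigma$ and $\ep$ by
their averages on each piece. This preserves the inequality. As the
grid is refined, the coefficients converge almost everywhere and the
solutions converge in $H^1$. So we may assume that on each piece
$\ep$ is constant and
$\sigma=\operatorname{diag}(\sigma_1,\sigma_2,\sigma_3)$ in suitable
orthogonal coordinates, with constants $\sigma_i\le c^2\ep$.

Following \cite{ms}, we replace $\sigma$ on this piece by the scalar
$$
c^2\ep\,f_1(Nx_1)f_2(Nx_2)f_3(Nx_3).
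$$
Here $f_i$ is periodic and equals $1$ except on a fraction
$\vartheta$ of the period. On that fraction it takes the value in
$(0,1]$ for which the mean of $1/f_i$ is $c^2\ep/\sigma_i$. The speed
is still at most $c$. The $i$-th corrector depends only on $x_i$, so
the homogenized tensor is diagonal, with entries
$\sigma_i\prod_{j\ne i}\bar f_j$. The means $\bar f_j$ lie in
$[1-\vartheta,1]$. By periodic homogenization and the locality of
$H$-convergence \cite{allaire}, the scattered fields converge weakly
in $H^1$, as $N\to\infty$, to those of the homogenized structure.
Letting $\vartheta\to0$ completes the proof. \qed

We can now state the main result.

\begin{theorem}\label{main}
Let $R>1$ and $c\ge1$, and let $c_*(R)$ be defined by \eqref{cstar}.
\begin{itemize}
\item[\rm(i)] If $c<c_*(R)$, then for every band $I$ there is
$\eta=\eta(R,c,I)>0$ such that
$$
\int_IS[\mu,\ep,\omega]\,d\omega\ge\eta
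$$
for all passive structures of radius $R$ and speed at most $c$.
\item[\rm(ii)] Suppose that $R\le7$ and $c\ge c_*(R)$, or that $R>7$
and $c\ge1+3.18/R$. Then there are isotropic, nondispersive,
piecewise constant structures $(\mu^k,\ep^k)$ of radius $R$, with
$1/\sqrt{\ep^k\mu^k}\le c$ everywhere, such that
$$
\lim_{k\to\infty}\int_IS[\mu^k,\ep^k,\omega]\,d\omega=0\qquad\mbox{for every band }I .
$$
\end{itemize}
\end{theorem}

\pf If (i) failed, there would be a cloaking sequence of speed at
most $c$, contrary to Proposition \ref{lower}. For $R\le7$, assertion
(ii) follows from Proposition \ref{build} and Lemmas \ref{iso} and
\ref{equiv}.

Let $R>7$ and $c_7=c_*(7)$. Since $g'\ge\sqrt{48}/7$ on $[7,\infty)$,
we have $7(c_7-1)\le7\pi/\sqrt{48}<3.18$. So it suffices to treat
$c=1+7(c_7-1)/R$. Put $\lambda=c_7/c>1$. Then $R-7=c(R-7\lambda)$,
and in particular $7\lambda<R$. Take a nondispersive cloaking
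sequence of radius $7$ and speed at most $c_7$, and dilate it by
$\lambda$. This only rescales the frequency, and the coating now
fills $\lambda<|y|<7\lambda$.

Let $\Theta$ be the radial bi-Lipschitz map which equals $y/\lambda$
for $|y|\le7\lambda$, has radial slope $c$ for $7\lambda\le|y|\le R$,
and is the identity for $|y|\ge R$. The change of variables
$x=\Theta(y)$ replaces $\mu^{-1}$ and $\ep$ by
$$
\frac{D\Theta\,\mu^{-1}D\Theta^\top}{\det D\Theta}\qquad\mbox{and}\qquad\frac{\ep}{\det D\Theta}.
$$
It does not alter the scattering coefficients, and it maps the core
$B_\lambda$ onto $D$. It multiplies the speed by at most
$\|D\Theta\|$. So the new speed is at most $c_7/\lambda=c$ in
$1<|x|<7$, and at most $c$ in $7<|x|<R$. Lemma \ref{iso} finishes the
proof. \qed

Thus for $R\le7$ the minimal speed is exactly $c_*(R)$, and it is
attained. It does not depend on the position or the width of the
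band, and it cannot be lowered by anisotropy, dispersion or loss.
For $R>7$, Theorem \ref{main} and \eqref{clower} place it in the
interval $(1+\pi/R,\,1+3.18/R]$.

The quantity $\int_IS\,d\omega$ measures the energy scattered from
pulses with spectrum in $I$. When it is small, $S$ is small outside a
set of frequencies of small measure, although narrow resonances are
not excluded. Let us also stress that the theorem bounds the speed
$1/\sqrt{\ep\mu}$ uniformly in $k$, but not the impedance
$\sqrt{\mu/\ep}$.

\section{Numerical examples}

The table below gives the root $c_*(R)$ of \eqref{cstar} for several
radii. For comparison it also gives the bound from the detour
argument of \cite{miller},
$$
c_{\rm det}(R)=\frac{\sqrt{R^2-1}+\arcsin(1/R)}{R}.
$$
This is the length of the shortest path around $D$ between two
antipodal points of $\p B_R$, divided by their distance.

\begin{center}
\begin{tabular}{c|cccccc}
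$R$ & $\to1$ & $1.5$ & $2$ & $3$ & $5$ & $7$\\ \hline
$c_*(R)$ & $4.60$ & $3.26$ & $2.65$ & $2.08$ & $1.64$ & $1.45$\\
$c_{\rm det}(R)$ & $1.57$ & $1.23$ & $1.13$ & $1.06$ & $1.02$ & $1.01$
\end{tabular}
\end{center}

For large $R$ the detour argument asks for an excess speed of about
$1/(2R^2)$, while the true excess is of order $1/R$. The detour
argument only tests signals which cross the cloak in a straight line.
By Lemma \ref{sets}, a passive cloak must also keep up with paths
which turn inside it.

\section{Conclusion}

In three dimensions, near-cloaking on a band of frequencies does not
require unbounded wave speeds. Isotropic, lossless and nondispersive
coatings of bounded speed make the integrated cross section of a
sound-hard ball, and hence of any target inside it, as small as
desired. For $R\le7$ the least speed which allows this is the
critical ratio $c_*(R)$ of a pursuit game, and no passive material
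does better. For $R>7$ we have determined the excess speed only up to
a factor $3.18/\pi<1.02$. Its exact value in that range, and the
impedance contrast needed for a given accuracy, are left open.

\end{document}
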